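\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem*{Question*}{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Remark]{Theorem}
\newtheorem{Proposition}[Remark]{Proposition}
\newtheorem{Lemma}[Remark]{Lemma}
\newtheorem{Corollary}[Remark]{Corollary}
\newtheorem*{Theorem*}{Theorem}
\newtheorem*{Corollary*}{Corollary}

\newcommand{\prf}{\par\noindent{\sc Proof.}\quad}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
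\newcommand{\mm}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\covol}{covol}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Torsion of Abelian varieties, uniformly in $p$]{The torsion of an Abelian variety over a function field, uniformly in the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an Abelian variety with trivial trace over the function field of a curve in characteristic $p$.

Question: Is the rational torsion of $A$ bounded in terms of the dimension of $A$ and the gonality of the curve alone?

We prove that it is. The bound includes the $p$-primary torsion and does not depend on $p$. In particular, $A$ has no rational point of order $p$ if $p$ is large, which extends a theorem of Igusa to all dimensions.

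As an application, the dimension in Raynaud's embedding theorem is unbounded already for group schemes of prime order: for every $g$ and all large $p$, some twisted form of $\mu_p$ over $\FF_p(t)$ lies in no Abelian variety of dimension at most $g$.
\end{abstract}

\maketitle

\section*{Introduction}

A theorem of Raynaud \cite[Th\'eor\`eme 3.1.1]{bbm} embeds any finite commutative group scheme over a field into an Abelian variety, but says nothing about the dimension that is needed. Liedtke \cite{li} examined the first case, that of twisted forms of $\mu_p$ and elliptic curves. He showed that dimension one suffices over $k((t))$ and whenever $p\leq11$, and that it does not suffice over $k(t)$ if $p\geq13$. This leaves open whether Abelian surfaces, or some other fixed dimension, would do.

\begin{Question*}[$\mathbf A$]
Is there an integer $g$ such that, for all $p$, each twisted form of $\mu_p$ over a field of characteristic $p$ embeds into an Abelian variety of dimension at most $g$?
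\end{Question*}

The obstruction in \cite{li} is Igusa's theorem \cite{igusa} that a non-isotrivial elliptic curve over $k(t)$ has no rational point of order $p$ if $p\geq13$. In higher dimension one needs the torsion conjecture for Abelian varieties over function fields, and in a strong form: a bound that is allowed to depend on $p$ cannot exclude a point of order $p$. Let us call an Abelian variety over the function field $K$ of a curve over $k$ \emph{traceless} if its $K/k$-trace is zero.

\begin{Question*}[$\mathbf B$]
Is the rational torsion of a traceless Abelian variety bounded in terms of its dimension and the gonality of the curve, independently of the characteristic?
\end{Question*}

Our main result is a positive answer to Question (B). Curves are smooth, projective and geometrically connected, and gonality is taken over $\bar k$.

\begin{Theorem*}
For all $g,d\geq1$ there is an integer $N(g,d)$ with the following property. Let $k$ be any field, $K$ the function field of a curve of gonality at most $d$ over $k$, and $A$ a traceless Abelian variety of dimension at most $g$ over $K$. Then
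$$\#A(K)_\tors\,\leq\,\#A(K^{\rm perf})_\tors\,\leq\,N(g,d).$$
\end{Theorem*}

There is no hypothesis on the reduction, the $p$-rank, the polarisations or the Kodaira--Spencer map of $A$. We obtain Igusa's theorem in all dimensions:

\begin{Corollary*}
If moreover $k$ has characteristic $p>N(g,d)$, then neither $\ZZ/p\ZZ$ nor $\mu_p$ is a subgroup scheme of $A$.
\end{Corollary*}

We also obtain a negative answer to Question (A):

\begin{Theorem*}
For every $g$ there is a $p_0(g)$ such that, for every field $k$ of characteristic $p>p_0(g)$, the twisted form of $\mu_p$ over $k(t)$ defined by $\sqrt[p-1]{t}$ lies in no Abelian variety of dimension at most $g$ over $k(t)$.
\end{Theorem*}

For finite $k$, this group scheme lies in an elliptic curve over every completion of $k(t)$. So the failure of the Hasse principle found in \cite{li} persists in every dimension.
\medskip

For elliptic curves, torsion over function fields was bounded by Levin \cite{levin}, Cojocaru--Hall \cite{ch} and Poonen \cite{poonen}. In characteristic zero, Bakker--Tsimerman \cite{bt} treated real multiplication, and Looper--Yap \cite{ly} proved the torsion conjecture in general. We quote their theorem for that characteristic. Gao--Gu \cite{gg} and Huang \cite{huang} then gave new proofs with better bounds. These last three works rely on Deligne's Arakelov inequality, which bounds the height of $A$ by its conductor. In characteristic $p$ this inequality already fails for Frobenius twists. Accordingly, \cite{ly} leaves positive characteristic open, \cite{gg} treats elliptic curves there, and \cite[Remark 1.2.1]{huang} announces an analogue of its results, which concern everywhere good reduction. We know of no earlier general bound for $g\geq2$ that is independent of $p$.

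The outline of our proof is that of \cite{gg}, and the use of the bad places goes back to Hindry--Silverman \cite{hs} and \cite{ly}. One restricts scalars to $k(t)$, finds sections of an ample line bundle that are small near the rational points at the bad places, and concludes with a slope inequality and a zero estimate. However, we do not bound the height of $A$. Three other steps take the place of such a bound.
\begin{enumerate}
\item We measure orders of vanishing by the Harder--Narasimhan filtration of the whole coordinate ring of the formal group, instead of by powers of the maximal ideal.
\item We show that the resulting finite subschemes, pulled back under a high power of Verschiebung, almost descend along Frobenius. The error is controlled by the conductor. The descended schemes are not subgroup schemes, but they serve as the kernel of an isogeny would.
\item At each bad place we prove that sections can be made small either near all rational torsion points, or very small near the origin. The slope inequality for the trivial group shows that the second alternative is rare.
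\end{enumerate}
\medskip

The sections have the following contents.

In Section \ref{sec:gen} we fix notation and collect facts on slopes, zero estimates and uniformisation.

In Section \ref{sec:formal} we bound the Hodge bundles from below and filter the formal group.

In Section \ref{sec:ver} we prove the descent statement (ii).

In Section \ref{sec:local} we prove the alternative (iii), including at wildly ramified places.

In Section \ref{sec:torsion} we answer Question (B), and in Section \ref{sec:twisted} we answer Question (A).

\section{Generalities}
\label{sec:gen}

In this section we set up the essential case of Question (B) and recall our tools. Up to and including Theorem \ref{simple}, $k$ is algebraically closed of characteristic $p>0$, and $A$ is a simple traceless Abelian variety of dimension $g$ over $K_0=k(t)$. The group $\Lambda=A(K_0)_\tors$ is finite by the Lang--N\'eron theorem \cite{conrad}. We write $a\ll b$ if $a\leq Cb$ for a constant $C$ that depends \emph{only on $g$}. The sum of closed subschemes of a group scheme is the schematic image of their product under addition.

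Let $\ell=3$ if $p\neq3$, and $\ell=5$ otherwise. Then $A$ is semistable over $K=K_0(A[\ell])$, and $\Gamma={\rm Gal}(K/K_0)$ has order $\ll1$. Let $B$ be the curve with function field $K$ and let $g_B$ be its genus. Let $S\subset B$ be the set of points at which $K/K_0$ is ramified or $A_K$ has bad reduction. It is not empty, since otherwise all $\ell$-power torsion of $A$ would be $K_0$-rational.

For $s\in S$ we put $\delta_s=1$ if $K/K_0$ is at most tamely ramified at $s$. Otherwise $\delta_s$ is the largest index of a non-trivial ramification group at $s$, in the lower numbering. We set
$$\ff=\sum_{s\in S}\delta_s,\qquad \eta=2g_B+1 .$$
The Hurwitz formula gives $\eta\ll\ff$.

For a vector bundle $\cF$ on $B$, let $\mu_{\max}(\cF)$ and $\mu_{\min}(\cF)$ be its extreme Harder--Narasimhan slopes. Let $\mu^+(\cF)$ and $\mu^-(\cF)$ be the supremum and infimum of these slopes over all finite covers of $B$. Degrees on a cover are always divided by the degree of the cover. Both $\mu^+$ and $\mu^-$ are additive in tensor products \cite{barton}. A bundle with $\mu_{\min}>2g_B-1$ is globally generated, so twisting and dualising gives
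\begin{equation}
\label{strong}
\mu^-(\cF)>\mu_{\min}(\cF)-\eta,\qquad \mu^+(\cF)<\mu_{\max}(\cF)+\eta,
\end{equation}
whatever the rank of $\cF$.

If $J$ is an ideal of finite colength in a regular local ring $R$ of dimension $c$, then its multiplicity is at most $c!\cdot{\rm length}(R/J)$ by Lech's inequality \cite{lech}. That is,
\begin{equation}
\label{lech}
{\rm length}(R/J^n)\,\leq\,(1+o(1))\,n^c\,{\rm length}(R/J)\qquad(n\to\infty).
\end{equation}

We need a zero estimate for arbitrary finite subschemes. The argument is that of Philippon \cite{phil}.

\begin{Lemma}
\label{zero}
Let $A'$ be a simple Abelian variety of dimension $g$ over a perfect field, $L$ an ample line bundle, and $Z\subset A'$ a finite subscheme containing $0$. If a non-zero section $f$ of $L$ vanishes on the $g$-fold sum $Z+\dots+Z$, then $\deg Z\leq3^gg!\,\chi(L)$.
\end{Lemma}

\prf
Let $Z_j$ be the $j$-fold sum, and let $X_j$ be the closed subscheme of those $z$ for which $f$ vanishes on $z+Z_j$. Then ${\rm div}(f)=X_0\supset\dots\supset X_g\ni0$, so $\dim X_j=\dim X_{j+1}$ for some $j<g$. Let $W$ be the reduced union of the components of $X_{j+1}$ of maximal dimension. Its stabiliser is finite because $A'$ is simple.

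Over the algebraic closure, let $H$ be the schematic intersection of the $X_j-w$ for all points $w\in W$. It contains $Z$. A point of $H$ translates $W$ onto a union of components of $X_j$, so $H$ is finite.

Now $X_j$ is the zero scheme of a section of the direct image $\cF$ on $A'$ of the pullback of $L$ under addition $A'\times Z_j\to A'$. This bundle is an iterated extension of translates of $L$. Hence $\cF^\vee\otimes L^3$ is an iterated extension of line bundles algebraically equivalent to $L^2$, and so it is globally generated. Therefore $H$ is cut out by sections of $L^3$. Then $g$ general such sections have a finite zero scheme, of degree $3^gg!\,\chi(L)$.
\qed\medskip

Finally, we recall Raynaud's uniformisation; see \cite{bl} and \cite[Chapters II, III]{fc}, and \cite{gubler} for canonical metrics. Let $s\in B$, with complete local ring $O=k[[u]]$ and fraction field $K_s$. There is an extension
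$$0\to T\to G\stackrel{\pi}{\to}\bar G\to0$$
over $O$ of an Abelian scheme by a split torus, and $A^{\rm an}=G^{\rm an}/Y$ for a lattice $Y\subset G(K_s)$. Let $r$ be the rank of $T$ and $X$ its character group. The valuation map $\trop:G^{\rm an}\to X^\vee_\RR$ sends $u^a$ to $a$ for $a\in X^\vee$. We use it to identify $Y$ with a subgroup of finite index in $X^\vee$. If $w^q=u$, then the N\'eron model of $A$ over $k[[w]]$ has the formal completion
\begin{equation}
\label{neron}
\bigl(\tfrac1qX^\vee\times G\bigr)/Y,\qquad\mbox{where $(y,z)$ stands for $w^{qy}z$.}
\end{equation}
We call $\{y\}\times G$ the \emph{component $y$}.

Let $L$ be a symmetric, rigidified, ample line bundle on $A$. Its pullback to $G^{\rm an}$ is $\pi^*M$ for an ample line bundle $M$ on $\bar G$. The polarisation gives an injection $\phi:Y\to X$, and $\langle\phi(y),y'\rangle$ extends to a scalar product on $X^\vee_\RR$. We have
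\begin{equation}
\label{degrees}
\chi(L)=[X:\phi Y]\,\chi(M),\qquad \covol(X^\vee)^2=[X:\phi Y]/[X^\vee:Y].
\end{equation}
Sections of $L^m$ are the $Y$-invariant Fourier series $f=\sum_{\xi\in X}f_\xi$. Here $f_\xi$ is a section of $M^m\otimes\OO_\xi$ on the generic fibre of $\bar G$, where $\OO_\xi\in\Pic^0(\bar G)$, and the $f_\xi$ can be chosen freely for $\xi$ in a set of representatives of $X/m\phi Y$. For the canonical metric, the minimal valuation of $f$ on $\trop^{-1}(y)$ is
\begin{equation}
\label{gauss}
\min_\xi\Bigl(v_\xi(f_\xi)+\frac m2\,|y-y_\xi|^2\Bigr).
\end{equation}
In this formula $v_\xi$ is the valuation given by the model $\bar G$, shifted by a constant, and $y_\xi=y_0-\xi/m$, where the scalar product identifies $X_\RR$ with $X_\RR^\vee$. This remains valid over finite extensions of $K_s$. In particular, $f$ has supremum norm at most $1$ if and only if all $v_\xi(f_\xi)\geq0$, and the supremum norm has an orthogonal basis that stays orthogonal over finite extensions.

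\section{The formal group}
\label{sec:formal}

In this section we filter the coordinate ring of the formal group of $A$ by slopes. Let $\cA$ and $\cA^\vee$ be the semi-Abelian models over $B$ of $A$ and of its dual, and let $\omega=(\Lie\cA)^\vee$. The height $\deg\omega$ is a non-negative integer, and it is the same for $A$ and $A^\vee$; see \cite[Chapters IX, XI]{mb}.

We first bound both Hodge bundles from below. The quotient construction in the proof is due to R\"ossler \cite{ro2} and Yuan \cite{yuan}.

\begin{Lemma}
\label{isogeny}
After a $K_0$-isogeny of $p$-power degree that does not decrease $\#\Lambda$, we have $\mu^+(\Lie\cA)\leq3\eta$ and $\mu^+(\Lie\cA^\vee)\leq3\eta$.
\end{Lemma}

\prf
Such isogenies do not change $K$ or $S$. Among the varieties so obtained we take one of minimal height. By (\ref{strong}) it suffices to show that both Lie algebras have $\mu_{\max}\leq2\eta$.

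Suppose that the maximal destabilising subbundle $W\subset\Lie\cA$ has slope $\mu>2\eta$. With $F_B$ the absolute Frobenius of $B$, we get
$$\mu_{\min}(F_B^*W)\geq p(\mu-\eta)>\mu .$$
Hence the $p$-operator $F_B^*W\to\Lie\cA$ vanishes. So $W$ is the Lie algebra of a finite flat subgroup scheme $H\subset\cA$ of height one, isomorphic to the Frobenius kernel of the vector group $W$. Since $W$ is $\Gamma$-stable, $H_K$ descends to $K_0$. The exact sequence
$$0\to W\to\Lie\cA\to\Lie(\cA/H)\to F_B^*W\to0$$
shows that dividing by $H$ lowers the height by $(p-1)\deg W>0$. As $A\to A/H$ is injective on points, this contradicts minimality.

If $\mu_{\max}(\Lie\cA^\vee)>2\eta$, we define $W$ and $H\subset\cA^\vee$ in the same way. Then $A'=(A^\vee/H)^\vee$ has smaller height than $A$, and the kernel of $A'\to A$ is the generic fibre of the Cartier dual $H^D$. This dual is the Frobenius kernel of the vector group $W^\vee$, so
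$$H^1_{\rm fl}(B,H^D)=H^0\bigl(B,W^\vee\otimes(F_{B*}\OO_B/\OO_B)\bigr)\subset\Hom(F_B^*W,\Omega_B)=0 .$$
By Grothendieck's biextension \cite[Expos\'es VIII, IX]{sga7}, a point $x\in A(K)$ defines an extension of $\cA^\vee$ by $\GG_m$ over $B$. Its splittings over $H$ form an $H^D$-torsor, whose generic fibre is the fibre of $A'\to A$ over $x$. This torsor is trivial. Thus $A'(K)\to A(K)$ is bijective, and so is $A'(K_0)\to A(K_0)$. This again contradicts minimality.
\qed\medskip

From now on $A$ is as in Lemma \ref{isogeny}. We view $S$ as a reduced divisor and put $\kappa=\lceil4\eta/\#S\rceil$. Then
$$\mu^-(\omega(\kappa S))\geq\eta,\qquad\kappa\cdot\#S\ll\ff .$$
Let $\cG$ be the formal group of $\cA$, dilated along $\kappa S$. That is, if $z_1,\dots,z_g$ are formal coordinates on $\cA$ near $s\in S$, then the $z_i/u^\kappa$ are coordinates on $\cG$. Let $\cR$ be its sheaf of coordinate rings and $\mm$ the augmentation ideal, so that $\mm^i/\mm^{i+1}={\rm Sym}^i(\omega(\kappa S))$.

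For $\lambda\geq0$, choose $i>\lambda/\eta$ and let $I(\lambda)\subset\cR$ be the preimage of the part of the Harder--Narasimhan filtration of $\cR/\mm^i$ with slopes $>\lambda$. This does not depend on $i$. By (\ref{strong}), multiplication by $\mm$ maps each step of the filtration into the next smaller one. In particular, $I(\lambda)$ is an ideal. We put
$$\Sigma(\lambda)=\Spec\cR/I(\lambda).$$
This scheme is finite and flat over $B$, is $\Gamma$-stable and contains the zero section.

\begin{Lemma}
\label{sigma}
The schemes $\Sigma(\lambda)$ have the following properties.
\begin{enumerate}
\item If $Z$ is finite and flat over $B$ and $\mu_{\max}(\OO_Z)\leq\lambda$, then every $B$-morphism $Z\to\cG$ factors through $\Sigma(\lambda)$.
\item $\Sigma(\lambda)\pm\Sigma(\lambda')\subset\Sigma(\lambda+\lambda'+2\eta)$.
\item $I(\lambda)^j\subset I(j(\lambda-\eta))$ for $\lambda>\eta$ and $j\geq1$.
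\item The limit $\nu=\lim_{\lambda\to\infty}\deg\Sigma(\lambda)/\lambda^g$ exists, and $0<\nu<\infty$.
\end{enumerate}
\end{Lemma}

\prf
A bundle with slopes $>\lambda$ has no non-zero map to one with slopes $\leq\lambda$. This gives (i). Together with (\ref{strong}) it gives (ii), for $Z=\Sigma(\lambda)\times_B\Sigma(\lambda')$, and also (iii).

By (iii) and (\ref{lech}), the upper limit in (iv) is at most $\deg\Sigma(\lambda)/(\lambda-\eta)^g$ for every $\lambda>\eta$. So it is finite and equal to the lower limit. It is positive because $\Sigma(\lambda)$ contains $\Spec\cR/\mm^i$ as soon as $i\,\mu^+(\omega(\kappa S))\leq\lambda$.
\qed\medskip

We have no uniform lower bound for $\nu$. It will cancel from the final inequality.

\section{Verschiebung}
\label{sec:ver}

In this section we pull back $\Sigma(\lambda)$ under Verschiebung and show that the result almost descends along Frobenius. The underlying principle, that slopes exceeding the degree of the logarithmic differentials force descent, is familiar from the study of purely inseparable points \cite{ro1}.

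Let $q>1$ be a power of $p$, and let $F:A\to A^{(q)}$ and $V:A^{(q)}\to A$ be the iterated Frobenius and Verschiebung. Let $\cN_A$ and $\cN$ be the N\'eron models over $B$ of $A$ and of $A^{(q)}$. For $x\in A(K_0)$, we map $\Sigma(\lambda)$ to $\cN_A$ by $z\mapsto x+z$ and define
$$\cP_x(\lambda)=\cN\times_{V,\,\cN_A}\Sigma(\lambda).$$
Its generic fibre is the subscheme $P_x(\lambda)=V^{-1}(x+\Sigma(\lambda)_K)$ of $A^{(q)}_K$.

\begin{Lemma}
\label{torsor}
The scheme $\cP_x(\lambda)$ is finite and flat of degree $q^g$ over $\Sigma(\lambda)$, and
$$\mu^+(\OO_{\cP_x(\lambda)})\,\leq\,\lambda+\eta+3gq\eta .$$
\end{Lemma}

\prf
We claim that $V:\cN\to\cN_A$ is a torsor under the Cartier dual $N$ of $\cA^\vee[F]$. This is classical at points of good reduction. At a point of bad reduction, $A^{(q)}$ is uniformised by $G^{(q)}$ and the lattice $F(Y)$, and $V$ is the identity on the torus. On component groups, $V$ induces the surjection $X^\vee/qY\to X^\vee/Y$. So $V$ is faithfully flat, and its kernel over $O$ is a finite flat extension of $Y/qY$ by $\bar G^{(q)}[V]$. On the other hand, $\cA^\vee[F]$ is an extension of $\bar G^\vee[F]$ by $\Hom(Y,\mu_q)$. The Weil pairing of the two kernels extends over $O$ by Grothendieck's biextension. It induces the usual perfect pairings on these graded pieces, which proves the claim.

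Hence $\cP=\cP_x(\lambda)$ is an $N$-torsor over $\Sigma(\lambda)$, and $\OO_\cP$ is a module over the coordinate ring of $\cA^\vee[F]$. The augmentation ideal $\mathfrak a$ of this ring satisfies $\mathfrak a^{gq}=0$ and $(\mathfrak a/\mathfrak a^2)^\vee=\Lie\cA^\vee$. We filter $\OO_\cP$ by the submodules killed by the powers of $\mathfrak a$. The first one consists of the invariants $\OO_{\Sigma(\lambda)}$. So the graded pieces embed into $(\Lie\cA^\vee)^{\otimes i}\otimes\OO_{\Sigma(\lambda)}$ with $0\leq i<gq$, and we conclude by Lemma \ref{isogeny} and (\ref{strong}).
\qed\medskip

We put
$$\tau=\eta+3gq\eta+q\bigl(2g_B+(\kappa+1)\#S\bigr),\qquad\mbox{so that}\qquad 2\eta\leq\tau\ll q\ff .$$

\begin{Proposition}
\label{descent}
For $x\in A(K_0)$ and $\lambda\geq0$ there is a finite subscheme $E\subset A$, defined over $K_0$, such that
$$P_x(\lambda)\,\subset\,E^{(q)}_K\,\subset\,P_x(\lambda+\tau).$$
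\end{Proposition}

\prf
Write $P=P_x(\lambda)$ and $\cP=\cP_x(\lambda)$. Let $E_K$ be the schematic image of $P$ under the projection $A^{(q)}_K\to A_K$ that lies over the $q$-th power map of $K$. It is $\Gamma$-stable, so it descends to $K_0$, and $P\subset E_K^{(q)}$.

Let $\Delta_K=\Spec K\otimes_{K^q}K$, with its projections $p_1,p_2$ to $\Spec K$. Since $A^{(q)}$ is defined over $K^q$, there is a canonical isomorphism $\iota:p_1^*A^{(q)}\to p_2^*A^{(q)}$. By flat base change, $E_K^{(q)}$ is the schematic image of
$$p_1^*P\stackrel{\iota}{\longrightarrow}p_2^*A^{(q)}\longrightarrow A^{(q)}_K .$$
Composing with $V$ and subtracting $x$ gives a morphism $\psi:p_1^*P\to A_K$ over $p_2$, with image supported at $0$. We have to show that $\psi$ factors through $\Sigma(\lambda+\tau)$.

We extend $\Delta_K$ to a scheme $\Delta$ that is finite and flat over $B$ under both projections. Away from $S$ it is $\Spec\OO_B\otimes_{\OO_B^q}\OO_B$. At $s\in S$, with uniformiser $u$, its ring is $\OO_{B,s}[\epsilon]/(\epsilon^q)$, where
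$$u_1:=p_1^*u=u,\qquad u_2:=p_2^*u=u\,(1+u^\kappa\epsilon).$$
The conormal bundle of $B$ in $\Delta$ is $\Omega_B((\kappa+1)S)$. Therefore $p_{2*}\OO_{p_1^*\cP}$ has a filtration with graded pieces $\OO_\cP\otimes\Omega_B((\kappa+1)S)^{\otimes i}$ for $0\leq i<q$. By Lemma \ref{torsor} its slopes are at most $\lambda+\tau$. In view of Lemma \ref{sigma}(i), it remains to extend $\psi$ to a morphism $p_1^*\cP\to\cG$ over $p_2$.

Away from $S$ the definition of $\psi$ makes sense for the Abelian scheme $\cA$. At $s\in S$ we work over $O$ and write $G$ multiplicatively. Let $\Spec R_1$ be a connected component of $\cP_O$. Its tautological point in $\cN$ lifts to $u^az$ with $a\in X^\vee$ and $z\in G^{(q)}(R_1)$. As $V$ is the identity on the torus, $x$ has a lift $u^ax'$ with $x'\in G(O)$ such that $V(z)/x'$ is the tautological point of $\Sigma(\lambda)$. In particular, $V(z)\equiv x'$ modulo $u^\kappa$.

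The uniformisation of $A^{(q)}$ is defined over $K_s^q$, so $\iota$ is induced by the analogous isomorphism for $G^{(q)}$. This is defined over $\Delta$ and is the identity on the torus. Thus $\psi$ is represented by
$$\frac{V(u_1^a\cdot\iota p_1^*z)}{u_2^a\cdot p_2^*x'}\,=\,(1+u^\kappa\epsilon)^{-a}\cdot\frac{V(\iota p_1^*z)}{p_2^*x'} .$$
This is a point of $p_2^*G$ with values in $R_1[\epsilon]/(\epsilon^q)$. It is trivial modulo $u^\kappa$, because $p_1$ and $p_2$ agree there. Its formal coordinates are therefore nilpotent and divisible by $u^\kappa$, and so it is a point of $\cG$.
\qed\medskip

We now change the point of view. Let $K'=K^{1/q}$, with curve $B'\to B$. The $q$-th power map $K'\to K$ is an isomorphism, and it identifies $A_{K'}$ with $A^{(q)}_K$. From now on we regard $\cN$ as the N\'eron model of $A$ over $B'$, and $\cP_x(\lambda)$ as a scheme over $B'$. By our convention, \emph{this divides all degrees of vector bundles by $q$}. The subscheme $P_x(\lambda)\subset A_{K'}$ has support $[q]^{-1}(x)$, and
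\begin{equation}
\label{sums}
P_x(\lambda)\pm P_{x'}(\lambda')\subset P_{x\pm x'}(\lambda+\lambda'+2\eta).
\end{equation}

Let $e_0=\max(g+1,\#\Gamma)$. Proposition \ref{descent} provides subschemes $E_x$, for $x\in\Lambda$, and $D$ of $A$, all defined over $K_0$, such that over $K'$
$$P_x(\tau)\subset E_x\subset P_x(2\tau),\qquad P_0(3e_0\tau)\subset D\subset P_0(4e_0\tau).$$
We put $D'=P_0(5e_0^3\tau)$. By (\ref{sums}),
\begin{equation}
\label{approx}
E_x-E_x\subset D,\qquad\underbrace{E_0+\dots+E_0}_{e_0}\subset D,\qquad\underbrace{D+\dots+D}_{e_0^2}\subset D'.
\end{equation}
By Lemma \ref{sigma}(iv) we can, and do, \emph{fix $q$ so large} that
\begin{equation}
\label{theta}
\deg D'\ll\Theta,\qquad\mbox{where}\quad\Theta=q^g\nu\tau^g .
\end{equation}
Thus $q$ depends on $A$, but none of the constants in $\ll$ do.

We also fix a symmetric, rigidified, ample line bundle $L$ on $A$ over $K_0$. After replacing it by a power, it extends to a line bundle $\cL$ on $\cN$ that induces the canonical metrics \cite[Chapters II, III]{mb}. In particular, $\cL$ has degree zero on torsion sections over finite covers of $B'$. The unit balls of the supremum norms on $H^0(A_{K'},L^m)$ define a vector bundle $\cV_m$ on $B'$ of rank $m^g\chi(L)$. Its local sections are sections of $\cL^m$ on $\cN$.

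\section{Local fields}
\label{sec:local}

In this section we count how many conditions make a section small along the $E_x$ at a bad place. We fix $s\in S$ and write
$$\delta=\delta_s,\qquad O'=k[[w]]\ \mbox{ with }w^q=u,\qquad R=O'/(u^\delta).$$
We work over $O'$, using the description (\ref{neron}) of $\cN$. \emph{All lengths are divided by $q$}, so that $R$ has length $\delta$. Degrees of finite $k$-schemes keep their usual meaning.

Let $\cE_x$, $\cD$ and $\cD'$ be the closures of $E_x$, $D$ and $D'$ in $\cN$. They are finite and flat over $O'$ by Lemma \ref{torsor}, and so they inherit the inclusions (\ref{approx}). The geometric points of $A[q]$ preserve $D'$ and permute the $q^r$ components in $\frac1qY/Y$ transitively. Hence, by (\ref{theta}),
\begin{equation}
\label{component}
\mbox{the degree of $\cD'$ on each component is }\ll\Theta/q^r .
\end{equation}

For a closed subscheme $Q\subset\cN_R$ with ideal $J\subset\OO_\cN$, we put
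$$h_Q(m,n)\,=\,\mbox{length of the image of }\ \cV_m\otimes O'\to H^0(\cN,\cL^m/J^n\cL^m).$$

\begin{Proposition}
\label{local}
There are closed subschemes $Q,Q'\subset\cN_R$ and real numbers $c\in[\frac12,g]$ and $b,b'>0$ such that
\begin{enumerate}
\item $Q$ contains $\cE_{x,R}$ for all $x\in\Lambda$, and $Q'$ contains $\cE_{0,R}$;
\item for every $\gamma>0$, all sufficiently large $m$ and $n=\lfloor\gamma m\rfloor$,
$$h_Q(m,n)\leq\delta\,b\,n^{c+1}m^{g-c},\qquad h_{Q'}(m,n)\leq\delta\,b'\,n^{g-c+1}m^{c};$$
\item $b\,b'\ll\Theta\,\chi(L)$.
\end{enumerate}
\end{Proposition}

We distinguish two cases. In \emph{Case I}, $r>0$ and $K/K_0$ is at most tamely ramified at $s$. In the remaining \emph{Case II}, we choose an element $\sigma\neq1$ of the inertia group, taken from the last ramification group if the ramification is wild. Let $e\leq e_0$ be its order. If $r>0$, then $e=p$ and $\sigma(u)\equiv u$ modulo $u^{\delta+1}$.

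The element $\sigma$ acts semilinearly on $G$, compatibly with the uniformisation, and trivially on $O/(u^\delta)$. So it induces an automorphism of the $R$-group scheme $G_R$. It is non-trivial on $G_k$. For $r=0$ this holds because $\sigma$ acts non-trivially on $A[\ell]$. For $r>0$, triviality on $G_k$ would imply triviality on $X$ and $Y$. Then $\sigma$ would be unipotent on $A[\ell]$, which is impossible for an element of order $p$.

The following lemma is where we use that the $E_x$ are defined over $K_0$, and not merely over $K'$.

\begin{Lemma}
\label{symmetry}
Let $E\subset A$ be a finite subscheme over $K_0$ whose closure $\cE\subset\cN$ is finite over $O'$.
\begin{enumerate}
\item For $a\in X^\vee$, the part of $\cE_k$ on the component $a/q$ is stable under translation by $a(\mu_q)\subset T_k$.
\item In Case II, the automorphism $\sigma\times\sigma$ of $\frac1qX^\vee\times G_R$ descends to $\cN_R$ and preserves $\cE_R$.
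\end{enumerate}
\end{Lemma}

\prf
For (i) we take $\sigma=1$ in what follows. Let $\Spec R_1$ be the part of $\cE$ on the component $a/q$, with tautological point $z\in G(R_1)$. Then $w^az$ is a point over $E$ with values in $R_1[1/u]$. Let $R_1^\sigma$ be $R_1$ with its $O$-algebra structure composed with $\sigma^{-1}$. By transport of structure we get $z^\sigma\in G(R_1^\sigma)$ such that $w^{\sigma a}z^\sigma$ also lies over $E$. The ring
$$R_2=R_1^\sigma[\rho]/\bigl(\rho^q-\sigma^{-1}(u)/u\bigr)$$
becomes a flat $O'$-algebra via $w\mapsto w\rho$. Since $w^{\sigma a}z^\sigma=(w\rho)^{\sigma a}\cdot\rho^{-\sigma a}z^\sigma$, flatness shows that $\rho^{-\sigma a}z^\sigma$ is an $R_2$-point of $\cE$ on the component $\sigma a/q$.

For $\sigma=1$, reduction modulo $w$ gives (i). In Case II with $r>0$, there is an $O'$-algebra map $R_2\to R_1/(u^\delta)$ with $\rho\mapsto1$. It shows that $\sigma\times\sigma$ preserves the preimage of $\cE_R$. For $E=\{0\}$ this says that it preserves $Y$, so (ii) follows. If $r=0$, then $\cE$ comes from a $\sigma$-stable subscheme over $O$, and (ii) is clear.
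\qed\medskip

\noindent{\sc Proof of Proposition \ref{local} in Case I.}\quad
Here $\delta=1$. Let $Y_1$ be the image under $\trop$ of the preimage of $\Lambda$ in $G(K_s)$, so that $Y\subset Y_1\subset X^\vee$. Let $Q$ be the union of the components $y\in\frac1qY_1$ of $\cN_R$. On each component $y\in\frac1qY$, let $Q'$ be the preimage under $\pi$ of the schematic image of $\cE_{0,R}$ in $\bar G_R$, and let $Q'$ be empty elsewhere. Then (i) holds.

Let $\cD^0$ be the part of $\cD$ on the component $0$, and let $l$ be the degree of the schematic image $\pi(\cD^0_k)$. Since $\cD^0$ is defined over $O$, the scheme $\pi(\cD^0_R)=\pi(\cD^0_k)\times_k\Spec R$ has length $l$. Over a finite extension of $O'$, the part of $\cE_0$ on any component lies in a translate of $\cD^0$, by (\ref{approx}). So the subschemes of $\bar G_R$ that define $Q'$ have length at most $l$.

To bound $l$, let $a\in Y_1$. Some $\cE_x$ meets the component $a/q$, so Lemma \ref{symmetry}(i) and (\ref{approx}) give $a(\mu_q)\subset\cD^0_k$. Let $U\subset T_k$ be the sum of these groups, for $a$ in a basis of $Y_1$. It is Cartier dual to the image of $X$ in $\Hom(Y_1,\ZZ/q\ZZ)$, so its order is at least $q^r/[X^\vee:Y_1]$. The scheme $U+\cD^0_k$ lies in $\cD'_k$. The group $U$ acts freely on it, and $\pi$ factors through the quotient. Hence its degree is at least $l\cdot\deg U$, and (\ref{component}) gives
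\begin{equation}
\label{l}
l\,\ll\,\Theta\,[X^\vee:Y_1]\,q^{-2r}.
\end{equation}

Now let $f\in\cV_m\otimes O'$ and fix a component $y$. By (\ref{gauss}), $f_\xi$ is divisible by $u^n$ on this component unless $|y-y_\xi|^2<2n/m$. For large $m$, the number of the latter $\xi$ is $\ll(nm)^{r/2}\covol(X^\vee)$. For $Q$, each of them imposes conditions of length at most $n\,m^{g-r}\chi(M)$. For $Q'$, each imposes conditions of length at most $2l\,n^{g-r+1}$, by (\ref{lech}) on the regular scheme $\bar G_{O'}$. There are $q^r[Y_1:Y]$ components to consider for $Q$, and $q^r$ for $Q'$. So (ii) holds with $c=r/2$ and
$$b\ll q^r\,[Y_1:Y]\covol(X^\vee)\,\chi(M),\qquad b'\ll q^r\covol(X^\vee)\,l .$$
Now (iii) follows from (\ref{l}) and (\ref{degrees}).
\qed\medskip

In Case II we consider the endomorphisms
$$\alpha=1-\sigma,\qquad\beta=1+\sigma+\dots+\sigma^{e-1}$$
of $\cN_R$. They satisfy $\alpha\beta=0$ and $e=\beta+\theta\alpha$, where $\theta$ is a sum of $e(e-1)/2$ powers of $\sigma$. For $\psi\in\{\alpha,\beta\}$ we put
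$$Q_\psi=\psi^{-1}(\cD_R),\qquad H_\psi=\bigl(\ker\psi|_{G_k}\bigr)^0_{\rm red}.$$
Then $H_\alpha=\beta(G_k)$ and $H_\beta=\alpha(G_k)$, and $H_\alpha\times H_\beta\to G_k$ is an isogeny. On each component, $Q_\psi$ is supported on finitely many cosets of $H_\psi$. By the \emph{generic length} of a scheme we mean the sum of its lengths at its generic points. Let $l_\psi$ be the largest generic length of $Q_\psi$ on a component.

\begin{Lemma}
\label{lengths}
We have $l_\alpha l_\beta\ll\delta^2\,\Theta/q^r$.
\end{Lemma}

\prf
Let $Z$ and $Z'$ be the parts of $Q_\alpha$ and $Q_\beta$ on components where the maxima are attained. Let $l_i$ and $l'_i$, for $0\leq i<q\delta$, be the generic lengths, not divided by $q$, of the $w$-adic graded pieces of $\OO_Z$ and $\OO_{Z'}$. Both sequences are non-increasing. Every $R$-module is a direct sum of cyclic ones, so the $i$-th graded piece of a tensor product over $R$ is the tensor product over $k$ of the $i$-th graded pieces. By Chebyshev's sum inequality, the generic length of $Z\times_RZ'$ is therefore
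$$\frac1q\sum_il_il'_i\,\geq\,l_\alpha l_\beta/\delta .$$

The difference map from $Z\times_RZ'$ to a component of $\cN_R$ is finite, and every irreducible component of the source dominates the target. Locally, the target is the product of a smooth $k$-variety and $\Spec R$. By semicontinuity on this variety, the fibre over some $R$-point $z_0$ has length at least $l_\alpha l_\beta/\delta$.

A point of this fibre is a point $z$ of $Z$ such that $\alpha z$ and $\beta(z-z_0)$ lie in $\cD_R$. Since $\sigma$ preserves $\cD_R$, (\ref{approx}) shows that $ez=\beta z+\theta\alpha z$ lies in $\beta z_0+\cD'_R$. Multiplication by $e$ on $G$ is finite and flat of degree at most $e^{2g}$. So by (\ref{component}) the fibre has length $\ll\delta\,\Theta/q^r$.
\qed\medskip

\noindent{\sc Proof of Proposition \ref{local} in Case II.}\quad
We take $Q=Q_\alpha$ and $Q'=Q_\beta$. Lemma \ref{symmetry}(ii) and (\ref{approx}) give (i). Let $c_\psi$ be the codimension of $H_\psi$. Then $c:=c_\alpha\geq1$ and $c_\beta=g-c$.

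Fix $\psi$. Let $T_\psi\subset T$ be the subtorus lifting the maximal torus of $H_\psi$, with rank $r_\psi$ and character group $X_\psi$. Let $\bar H_\psi=H_\psi/T_{\psi,k}$, let $M_\psi$ be the pullback of $M$ to $\bar H_\psi$, and let $Y_\psi=\ker\psi|_Y$. Let $d_\psi$ be the index of the image of $\phi Y_\psi$ in $X_\psi$, and put $\chi_\psi=d_\psi\,\chi(M_\psi)$.

The polarisation is $\sigma$-invariant. So the parts for $\alpha$ and for $\beta$ are orthogonal, both in $Y$ and in $\bar G_k$. Moreover, $e$ kills the cokernels of $Y_\alpha\oplus Y_\beta\to Y$ and $X\to X_\alpha\oplus X_\beta$, and the kernel of $\bar H_\alpha\times\bar H_\beta\to\bar G_k$. With (\ref{degrees}) we get
\begin{equation}
\label{orth}
\chi_\alpha\chi_\beta\ll\chi(L),\qquad r_\alpha+r_\beta=r .
\end{equation}

Let $J_y$ be the ideal of $Q_\psi$ on the component $y\in\frac1qX^\vee$, viewed on $G_{O'}$. It is $T_\psi$-invariant, depends only on $\psi y$, and is the unit ideal unless $\psi y\in\frac1qY$. On this component, a section $f\in\cV_m\otimes O'$ is the sum of its $T_\psi$-isotypic parts $f_{y,\zeta}$, for $\zeta\in X_\psi$. It lies in $J_y^n$ if and only if all of these do.

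Suppose $\psi y=\psi y'$. Then $\langle\xi,y-y'\rangle$ depends only on the restriction of $\xi$ to $T_\psi$. So $f_{y,\zeta}$ and $f_{y',\zeta}$ differ by a power of $w$ that does not depend on $f$. By (\ref{gauss}), for given $\psi y$ and $\zeta$ there is a $y$ for which this power is least, and the condition for that $y$ implies the others. Since $f$ and $Q_\psi$ are $Y$-invariant, it suffices to impose one such condition for each $Y$-orbit of pairs $(\psi y,\zeta)$. The relevant $\psi y$ lie in $\frac1{eq}\psi Y$, and $Y_\psi$ acts on $X_\psi$ by translation through $m\phi$. So the number of orbits is at most
$$(eq)^{r-r_\psi}\,m^{r_\psi}d_\psi .$$

To bound the length of one condition, we filter $\OO/J_y^n$ by the powers of its nilradical. Every $k$-point of $H_\psi$ lifts to a point of $G(O')$ whose image in $G(R)$ is killed by $\psi$, because $H_\psi$ is the image of the other endomorphism. Translation by this lift preserves $J_y$. So the graded pieces, which are $T_\psi$-equivariant sheaves on cosets of $H_\psi$, descend to translation-invariant sheaves on $\bar H_\psi$. Such sheaves are iterated extensions of line bundles in $\Pic^0$, by \cite[Theorem 4.17]{mukai}. Each of these line bundles contributes $m^{\dim\bar H_\psi}\chi(M_\psi)$ dimensions to the $\zeta$-isotypic sections. Their number is the generic length of $\OO/J_y^n$, which we bound by (\ref{lech}) in dimension $c_\psi+1$. Hence, for large $n$, one condition has length at most
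$$2\,l_\psi\,n^{c_\psi+1}\,m^{\dim\bar H_\psi}\chi(M_\psi).$$
Altogether,
$$h_{Q_\psi}(m,n)\,\ll\,q^{r-r_\psi}\chi_\psi\,l_\psi\cdot n^{c_\psi+1}m^{g-c_\psi}.$$
This is (ii), with $bb'\ll q^r\chi_\alpha\chi_\beta\,l_\alpha l_\beta/\delta^2$. Now (iii) follows from (\ref{orth}) and Lemma \ref{lengths}.
\qed

\section{The torsion subgroup}
\label{sec:torsion}

In this section we answer Question (B). We apply one global inequality twice, first to the trivial group and then to $\Lambda$. Let $b_s,b'_s,c_s$ be the numbers given by Proposition \ref{local} at $s\in S$. For $\gamma>0$ we put
$$S(\gamma)=\{s\in S\,|\,b_s\gamma^{c_s}\leq\chi(L)/2\},\qquad S'(\gamma)=\{s\in S\,|\,b'_s\gamma^{g-c_s}\leq\chi(L)/2\},$$
and we set $\varrho=(\chi(L)/\Theta)^{1/g}$.

\begin{Proposition}
\label{global}
For every $\gamma>0$,
$$\gamma\sum_{s\in S(\gamma)}\delta_s\,\ll\,\frac{\varrho\,\ff}{(\#\Lambda)^{1/g}}\qquad\mbox{and}\qquad\gamma\sum_{s\in S'(\gamma)}\delta_s\,\ll\,\varrho\,\ff .$$
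\end{Proposition}

\prf
We prove the first inequality. For the second, replace $\Lambda$, $S(\gamma)$ and $Q$ by $\{0\}$, $S'(\gamma)$ and $Q'$. Let $m=m_1^2$ tend to infinity with $m_1$ prime to $p$, and put
$$n=\lfloor\gamma m\rfloor,\qquad j=\bigl\lceil7g^2\varrho\,m\,(\#\Lambda)^{-1/g}\bigr\rceil,\qquad\lambda=j\tau/2 .$$
Terms $O(1)$ may depend on everything except $m$. Let $\cW$ be the direct sum, over $x\in\Lambda$, of the direct images on $B'$ of the pullbacks of $\cL^m$ to $\cP_x(\lambda)$. We study the restriction map $\cV_m\to\cW$.

First, this map is injective for large $m$. Otherwise its generic kernel, being $\Gamma$-stable, contains a section $f\neq0$ defined over the perfect closure of $K_0$. The variety $A$ is still simple over this field, and the disjoint union $Z$ of the $P_x(\lambda/g-2\eta)$ is defined over it. By (\ref{sums}), $f$ vanishes on the $g$-fold sum of $Z$. But Lemma \ref{sigma}(iv) gives
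$$\deg Z\,\sim\,\#\Lambda\cdot\Theta\cdot(j/2g)^g\,\geq\,(7g/2)^g\,m^g\chi(L),$$
which contradicts Lemma \ref{zero}.

Secondly, $\mu_{\max}(\cW)\leq\lambda/q+O(1)$. Indeed, the graded pieces of the Harder--Narasimhan filtration of $\OO_{\Sigma(\lambda)}$ are killed by $\mm$, and as bundles on $B'$ they have $\mu^+\leq(\lambda+\eta)/q$. By flatness, $\cW$ is an iterated extension of their tensor products with the direct images of $\cL^m$ from the schemes $V^{-1}(x)\subset\cN$. Over a finite cover of $B'$, the structure sheaf of $V^{-1}(x)$ has a filtration by ideals whose graded pieces are line bundles on torsion sections. This filtration does not depend on $m$, and $\cL$ has degree zero on these sections. The bound follows.

Thirdly, the slope of $\cV_m$ is at least $-O(1)$. Up to $O(1)$ it is the slope of $H^0(L^m)$ with its supremum norms, which by (\ref{gauss}) we may compute over a finite extension. There, pullback under $[m_1]$ gives
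$$H^0(L^m)=\bigoplus_{L'\in A^\vee[m_1]}H^0(L\otimes L'),$$
and it is isometric on each summand. Each $L\otimes L'$ is the translate of $L$ by a torsion point, so each summand has the same degree as $H^0(L)$. Hadamard's inequality gives the bound.

Finally, let $s\in S(\gamma)$, let $J$ be the ideal of $Q$, and let $\cV'_s\subset\cV_m\otimes O'$ be the lattice of sections lying in $J^n\cL^m$. By Proposition \ref{local}(ii), its colength is at most $\frac12\delta_sn\cdot{\rm rank}\,\cV_m$. For each $x\in\Lambda$, the ideal $J$ is contained in $(u^{\delta_s})+I_x$, where $I_x$ is the ideal of $\cE_x$. As $E_x\supset P_x(\tau)$ and $\tau\geq2\eta$, Lemma \ref{sigma}(iii) shows that $I_x^j$ vanishes on $P_x(\lambda)$, and hence on the flat scheme $\cP_x(\lambda)$. Therefore $u^{-\delta_s(n-j)}\cV'_s$ maps into $\cW\otimes O'$.

We replace the lattice of $\cV_m$ by this one at every $s\in S(\gamma)$. The resulting bundle still injects into $\cW$, and comparing slopes gives
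$$\sum_{s\in S(\gamma)}\delta_s\Bigl(\frac n2-j\Bigr)\,\leq\,\frac{j\tau}{2q}+O(1).$$
Since $\tau\ll q\ff$, the assertion follows on dividing by $m$ and letting $m\to\infty$.
\qed

\begin{Theorem}
\label{simple}
Let $k$ be an algebraically closed field of positive characteristic, and let $A$ be a simple traceless Abelian variety of dimension $g$ over $k(t)$. Then $\#A(k(t))_\tors$ is bounded in terms of $g$ alone.
\end{Theorem}

\prf
By the second inequality of Proposition \ref{global}, there is a $C\geq1$, depending only on $g$, such that $\sum_{s\in S'(C\varrho)}\delta_s\leq\ff/2$. For any other $s\in S$ we have $b'_s(C\varrho)^{g-c_s}>\chi(L)/2$. Hence Proposition \ref{local}(iii) gives
$$b_s\varrho^{c_s}\,\ll\,C^g\,\Theta\varrho^g\,=\,C^g\chi(L).$$
Since $c_s\geq\frac12$, there is an $\varepsilon\in(0,1)$, depending only on $g$, such that all these $s$ lie in $S(\varepsilon\varrho)$. The first inequality of Proposition \ref{global} now gives
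$$\varepsilon\varrho\,\ff/2\,\ll\,\varrho\,\ff\,(\#\Lambda)^{-1/g}.$$
As $\ff>0$, we conclude that $\#\Lambda\ll1$.
\qed\medskip

We now drop our standing notation and deduce the main result.

\begin{Theorem}
\label{main}
For all $g,d\geq1$ there is an integer $N(g,d)$ such that $\#A(K^{\rm perf})_\tors\leq N(g,d)$ whenever $K$ is the function field of a curve of gonality at most $d$ over any field $k$, and $A$ is a traceless Abelian variety of dimension at most $g$ over $K$. So the answer to Question (B) is positive.
\end{Theorem}

\prf
The trace commutes with extension of $k$ by \cite{conrad}, so we may take $k$ algebraically closed. In characteristic zero, \cite[Theorem 1.1]{ly} bounds the order of a rational torsion point in terms of $g$ and $d$, and hence the order of the torsion group.

In characteristic $p$, a map of minimal degree to $\mathbb P^1$ is separable. So $K$ is a separable extension of $k(t)$ of degree at most $d$. The Weil restriction of $A$ to $k(t)$ is an Abelian variety of dimension at most $gd$, with group of rational points $A(K)$. It is traceless by adjunction. It has a filtration with at most $gd$ simple quotients, which are traceless by Poincar\'e reducibility. Taking rational torsion points is left exact, so Theorem \ref{simple} bounds $\#A(K)_\tors$.

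Finally, $A(K^{1/p^n})\cong A^{(p^n)}(K)$, and $A^{(p^n)}$ is traceless because it is isogenous to $A$. So the same bound holds over $K^{\rm perf}$.
\qed

\begin{Corollary}
In the situation of Theorem \ref{main}, if $k$ has characteristic $p>N(g,d)$, then $A$ contains neither $\ZZ/p\ZZ$ nor $\mu_p$.
\end{Corollary}

\prf
The first assertion is immediate. If $\mu_p\subset A$, then $(A/\mu_p)^\vee$ is traceless and contains $\ZZ/p\ZZ$.
\qed

\section{Twisted forms of $\mu_p$}
\label{sec:twisted}

In this last section we answer Question (A). A twisted form $\widetilde\mu_p$ of $\mu_p$ over a field $K$ of characteristic $p$ is given by a Galois character with values in $\FF_p^\times$, or equivalently by a class in $K^\times/K^{\times(p-1)}$. We call the cyclic extension cut out by this character its \emph{splitting field}. In the next result the Abelian variety need not be traceless.

\begin{Theorem}
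\label{twisted}
Let $K$ be the function field of a curve over an algebraically closed field of characteristic $p$. Let $\widetilde\mu_p$ be a twisted form of $\mu_p$ over $K$ whose splitting field $K_1$ has gonality at most $d$. If $\widetilde\mu_p$ embeds into an Abelian variety of dimension at most $g$ over $K$, then
$$[K_1:K]\,\leq\,\max\bigl(N(g,d),\,\#{\rm GL}_{2g}(\FF_5)\bigr).$$
\end{Theorem}

\prf
Having prime order, $\widetilde\mu_p$ embeds into a simple subquotient $A$ of the given variety. Then $A'=(A/\widetilde\mu_p)^\vee$ is simple and contains the Cartier dual of $\widetilde\mu_p$. So $A'$ has a point of order $p$ with field of definition $K_1$. If $A'$ is traceless over $K_1$, then $[K_1:K]<p\leq N(g,d)$.

Suppose now that $A'$ has non-zero trace over some finite Galois extension of $K$. The image of the trace is Galois stable, so it is all of $A'$. Hence every geometric torsion point of $A'$ is rational over that extension.

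If this applies to $K_1$, then $K_2=K(A'[\ell])$ is contained in $K_1$, where $\ell\in\{3,5\}$ is different from $p$. The finite group ${\rm Gal}(K_1/K_2)$ acts on the $\ell$-adic Tate module, and trivially modulo $\ell$. So it acts trivially, and $A'(K_2)$ has infinite torsion. By the Lang--N\'eron theorem, $A'$ has non-zero trace over $K_2$. Thus our point of order $p$ is $K_2$-rational, and $K_1=K_2$.
\qed

\begin{Corollary}
\label{raynaud}
For every $g$ there is a $p_0(g)$ with the following property. If $k$ is any field of characteristic $p>p_0(g)$, then the twisted form of $\mu_p$ given by the class of $t$ embeds into no Abelian variety of dimension at most $g$ over $k(t)$. So the answer to Question (A) is negative.
\end{Corollary}

\prf
Over $\bar k(t)$, its splitting field $\bar k(\sqrt[p-1]{t})$ has degree $p-1$ and gonality one.
\qed\medskip

By \cite[Theorem 3.1]{li}, all twisted forms of $\mu_p$ over a Laurent series field of characteristic $p$ embed into elliptic curves. Combining this with Corollary \ref{raynaud}, we obtain

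\begin{Corollary}[No Hasse principle in any dimension]
Let $k$ be a finite field of characteristic $p>p_0(g)$. There is a twisted form of $\mu_p$ over $k(t)$ that embeds into an elliptic curve over every completion of $k(t)$, but into no Abelian variety of dimension at most $g$ over $k(t)$. \qed
\end{Corollary}

\end{document}
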